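\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newtheorem{cor}{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\DeclareMathOperator*{\avg}{avg}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}\ }
\newcommand{\pf}{\noindent{\it Proof.}\ }
\newcommand{\fin}{\hfill$\Box$\medskip}
\title{Complete solutions of the fully nonlinear Yamabe problem
on domains of the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

We determine the domains of the sphere on which the fully nonlinear
Yamabe problem of positive curvature has a complete solution. Apart
from the once punctured sphere, they are the domains which carry some
complete conformal metric whose Schouten tensor lies in the given cone.
Nothing is assumed about the boundary, and the equation need not be
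variational. In particular, Schoen's existence theorem for finitely
punctured spheres holds for the $\sigma_k$-curvature whenever $k<n/2$.
Our starting point is the way in which A.~Li and Y.Y.~Li \cite{LL}
derive gradient estimates from moving spheres.

Throughout, $n\ge3$ and $g_0$ is the round metric of $\Sn$. For a metric
$g$ we write $\lambda(A_g)$ for the eigenvalues, relative to $g$, of the
Schouten tensor
$A_g=\frac1{n-2}\big(Ric_g-\frac{R_g}{2(n-1)}g\big)$.
The hypotheses on the curvature function are those of \cite{LL}:
\begin{gather}
\Gamma\subset\R^n\mbox{ is an open convex symmetric cone},\quad
(0,\infty)^n\subset\Gamma\subset\{\textstyle\sum\lambda_i>0\},\label{h1}\\
f\in C^\infty(\Gamma)\cap C^0(\overline\Gamma)
\mbox{ is symmetric and concave},\quad f|_{\partial\Gamma}=0,\label{h2}\\
f_{\lambda_i}(\lambda)>0\ \ (1\le i\le n),\quad
\lim_{s\to\infty}f(s\lambda)=\infty\qquad
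\mbox{for }\lambda\in\Gamma.\label{h3}
\end{gather}
A conformal metric means a smooth metric pointwise conformal to $g_0$.

\begin{thm}\label{t1}
Assume (\ref{h1})--(\ref{h3}), and let $\Omega\subset\Sn$ be a domain.
There is a complete conformal metric $g$ on $\Omega$ with
\begin{equation}\label{main}
f(\lambda(A_g))=1,\qquad\lambda(A_g)\in\Gamma,
\end{equation}
if and only if $\Sn\setminus\Omega$ is not a single point and $\Omega$
carries a complete conformal metric $\hat g$ with
$\lambda(A_{\hat g})\in\Gamma$.
\end{thm}

\begin{rem}
The curvature of $\hat g$ may be unbounded, and
$f(\lambda(A_{\hat g}))$ may tend to zero at $\partial\Omega$. The
corresponding existence theorem on closed locally conformally flat
manifolds is \cite[Theorem 1]{LL}.
\end{rem}

The main examples are $(f,\Gamma)=(\sigma_k^{1/k},\Gamma_k)$, where
$\sigma_k$ is the $k$-th elementary symmetric function and
$\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$.

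For $k=1$, the description of the domains on which (\ref{main}) has a
complete solution is the positive case of a problem of Schoen and Yau
\cite{SY}. The negative and the scalar flat cases were settled by
Labutin \cite{La} and Karakhanyan \cite{K}. In the positive case Schoen
\cite{S} constructed solutions when the complement is any finite set
with at least two points, and Mazzeo and Pacard \cite{MP} treated
unions of submanifolds. Recently W.~Li and H.~Zhang \cite{LiZh} have
reached more general closed sets by gluing, and H.~Chen and L.~Ma
\cite{CM} have treated isolated singularities on other closed manifolds.

For $k\ge2$, restrictions on the size of the complement were found by
Chang, Hang and Yang \cite{CHY}, Gonz\'alez \cite{G}, and J.~Li, Liu and
X.-N.~Ma \cite{LLM}. Radial solutions were classified by Chang, Han and
Yang \cite{CHaY}, and isolated singularities were described by Han, Li
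and Teixeira \cite{HLT}. Solutions with isolated singularities were
constructed under symmetry or nondegeneracy hypotheses by Mazzieri and
Ndiaye \cite{MN}, Mazzieri and Segatti \cite{MS}, and Silva Santos
\cite{Sa}. For $k=2$, Espinal and Gonz\'alez \cite{EG} constructed
solutions singular along submanifolds. These constructions use gluing.
As far as we know, existence for an arbitrary finite set was open for
every $2\le k<n/2$.

Theorem \ref{t1} will be deduced from a more precise statement. It
involves the condition
\begin{equation}\label{cyl}
(-1,1,\dots,1)\in\Gamma,
\end{equation}
which says that the Schouten tensor of $\R\times\mathbb S^{n-1}$ lies in
the cone. If $\mu$ is defined by $(-\mu,1,\dots,1)\in\partial\Gamma$,
then (\ref{cyl}) means $\mu>1$. For $\Gamma_k$ one has $\mu=(n-k)/k$.

\begin{thm}\label{t2}
Assume (\ref{h1})--(\ref{h3}) and (\ref{cyl}). Let $\Omega\subset\Sn$ be
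a domain carrying a complete conformal metric $\hat g$ with
$\lambda(A_{\hat g})\in\overline\Gamma$. Then for every closed set
$E\subset\Sn\setminus\Omega$ with at least two points, (\ref{main}) has
infinitely many complete conformal solutions on $\Sn\setminus E$.
\end{thm}

\begin{cor}\label{c1}
Assume (\ref{h1})--(\ref{h3}) and (\ref{cyl}). Let $E\subset\Sn$ be a
closed set with at least two points whose Hausdorff measure of
dimension $(\mu-1)/2$ vanishes. Then (\ref{main}) has a complete
conformal solution on $\Sn\setminus E$. In particular, for a nonempty
finite set $E$, the $\sigma_k$-Yamabe equation in $\Gamma_k$ has a
complete conformal solution on $\Sn\setminus E$ if and only if $k<n/2$
and $E$ has at least two points.
\end{cor}

\begin{rem}
In \cite{LL}, the comparison of a solution with its Kelvin transforms is
turned into a bound for the logarithmic gradient which depends neither
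on the size of the solution nor on ellipticity constants. We use that
bound in place of a linearized theory. We put sources at finitely many
points of $E$, and allow a source to act only when a certain length near
it does not exceed a prescribed value. The gradient bound passes this
information from the acting sources to all nearby points. The main new
ingredient, Lemma \ref{remov}, then shows that the sources at very small
scales have no effect in the limit, so that a degree computed with two
sources persists.
\end{rem}

We begin with the proof of Theorem \ref{t2}. As in \cite{LL,LL2}, we may
take $f$ homogeneous of degree one: replace it by the function
$\tilde f$ defined by $f(\lambda/\tilde f(\lambda))=1$. Let $U$ be the
convex cone of symmetric matrices with eigenvalues in $\Gamma$, and put
$F(M)=f(\lambda(M))$ and $a=\frac{n-2}2$. The function $F$ is concave and
homogeneous, hence superadditive on $\overline U$.

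For a function $v$ on an open subset of $\Sn$ or of $\R^n$, let $A[v]$ be
the Schouten tensor of $e^{2v}g_0$ or of $e^{2v}|dx|^2$, written in an
orthonormal frame of the background metric:
\[
A[v]=-\nabla^2v-Q(\nabla v)+A_0,\qquad Q(p):=\tfrac12|p|^2I-p\otimes p .
\]
Here $A_0=I/2$ on $\Sn$ and $A_0=0$ on $\R^n$. A smooth $v$ is called
{\it admissible} if $A[v]\in\overline U$, and a {\it solution} if
$A[v]\in U$ and $F(A[v])=e^{2v}$. By (\ref{cyl}) there is
$\gamma\in(0,1)$ with
\begin{equation}\label{gam}
Q(p)-2\gamma|p|^2I\in\overline U\qquad\mbox{for all }p\in\R^n .
\end{equation}

We shall use the following {\it local estimates}. Let $v\in C^4$ satisfy
$A[v]\in U$ and $F(A[v])=\Psi(x,v)>0$ in a ball. On the concentric ball
of half the radius, $|\nabla v|+|\nabla^2v|$ is bounded in terms of
$(f,\Gamma)$, the ball, $\sup|v|$ and the $C^2$ norm of $\Psi$ on the
relevant range. This is due to S.~Chen \cite{Ch}; for earlier versions see
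\cite{GW,LL1}. If $\Psi$ is also bounded away from zero, the
Evans--Krylov and Schauder theorems bound the higher derivatives as far
as the regularity of $\Psi$ permits.

Write $\Lambda=\Sn\setminus\Omega$ and $\hat g=e^{2V}g_0$. After a
M\"obius transformation we identify $\Sn$ with $\R^n\cup\{\infty\}$ in
such a way that $\infty\in\Omega$ and the points $x_1=(1,0,\dots,0)$ and
$x_2=-x_1$ lie in $E$. For a function $v$ on the sphere let
$\bar v=v+\log\frac2{1+|x|^2}$, so that $e^{2v}g_0=e^{2\bar v}|dx|^2$.
Open Euclidean balls are denoted by $B(x,t)$, mean values by $\avg$, and
the spherical distance by $d$, with $d(x,\emptyset)=\pi$.

\step1 {\it Admissible functions.}

If $w=\int w_\alpha\,d\alpha$ is an average of admissible functions with
respect to a probability measure, then
\begin{equation}\label{conv}
A[w]=\int A[w_\alpha]\,d\alpha+\int Q(\nabla w_\alpha-\nabla w)\,d\alpha .
\end{equation}
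Hence $w$ is admissible and $F(A[w])\ge\int F(A[w_\alpha])\,d\alpha$.

Let $\chi_k$ be smooth, concave and nondecreasing, equal to the identity
on $(-\infty,k]$ and constant on $[k+1,\infty)$. In the flat background
\[
A[\chi_k(w)]=\chi_k'A[w]-\chi_k''\nabla w\otimes\nabla w
+\chi_k'(1-\chi_k')Q(\nabla w).
\]
So if $w$ is admissible outside a compact subset of $\R^n$ and tends to
$+\infty$ at that set, then $\chi_k(w)$ extends to an admissible function
on $\R^n$.

\begin{lem}\label{aver}
Let $w$ be admissible on $\R^n$, let $\rho>0$, and set
\[
w^{[\rho]}(x)=\frac12\avg_{h\in B(0,\rho)}\int_0^1w(x+sh)\,ds .
\]
Then
$A[w^{[\rho]}](x)-\frac{\gamma}{4\rho^2}
\big(w(x)-\avg_{B(x,\rho)}w\big)^2I\in\overline U$.
\end{lem}

\pf The function $w^{[\rho]}$ is an average of translates of $w$ and of
the admissible function $0$, the latter having weight $\frac12$. The
variance of their gradients at $x$ is at least
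\[
\frac14\avg_{h\in B(0,\rho)}\int_0^1|\nabla w(x+sh)|^2ds
\ge\frac1{4\rho^2}\Big(w(x)-\avg_{B(x,\rho)}w\Big)^2 .
\]
Now apply (\ref{conv}) and (\ref{gam}). \fin

By (\ref{h1}), $e^{a\bar v}$ is superharmonic wherever $v$ is admissible.
For $v$ defined on $\Omega$ put
\[
m_v(x,t)=\inf_{B(x,t)\setminus\Lambda}\bar v,\qquad x\in\R^n,\ t>0 .
\]
The next lemma is essentially known; see \cite{SY,CHY} for the first
assertion and \cite{La,K} for the averaging argument in the second.

\begin{lem}\label{polar}
$V(y)\to+\infty$ as $y\to\Lambda$, and
$\int_0^1e^{m_V(x,t)}dt=\infty$ for all $x\in\Lambda$.
\end{lem}

\pf Let $u=e^{a\bar V}$. Testing $-\Delta u\ge0$ with $\zeta^2u^{-s-1}$
gives $\int\zeta^2|\nabla u^{-s/2}|^2\le\int u^{-s}|\nabla\zeta|^2$ for
$s>0$. For $y$ near $\Lambda$ let $D_i$ be the $\hat g$-ball about $y$ of
radius $\frac12+2^{-i-1}$, and let
$q_i=\frac na\big((\frac n{n-2})^i-1\big)$. Take $s=q_i+2/a$ and a cutoff
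$\zeta$ between $D_{i+1}$ and $D_i$ with $|\nabla\zeta|\le C2^iu^{1/a}$.
The Sobolev inequality gives
\[
\Big(\int_{D_{i+1}}u^{-q_{i+1}}dx\Big)^{\frac{n-2}n}
\le C4^i\int_{D_i}u^{-q_i}dx ,
\]
and iteration yields $u(y)^{-n/a}\le C|D_0|$. By completeness, $D_0$
leaves every compact subset of $\Omega$ as $y\to\Lambda$. So its Lebesgue
measure tends to zero, and $u(y)\to\infty$.

Extended by $+\infty$ on $\Lambda$, the function $u$ is therefore
superharmonic on $\R^n$. Since $1/a<\frac n{n-2}$, the weak Harnack
inequality gives $\avg_{B(x,t)}e^{\bar V}\le Ce^{m_V(x,t)}$. Let
$x\in\Lambda$ and $t_1>{\rm diam}\,\Lambda$. Every segment of length $t_1$
issuing from $x$ has infinite $\hat g$-length. Integrating over the
directions,
\[
\infty=\int_{B(x,t_1)}e^{\bar V(y)}|y-x|^{1-n}dy
\le C\int_0^{2t_1}\avg_{B(x,t)}e^{\bar V}\,dt
\le C\int_0^{2t_1}e^{m_V(x,t)}dt .
\]
The last integrand is finite and nonincreasing, so the divergence occurs
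at $t=0$. \fin

In particular $\Lambda$ is a polar set. It does not disconnect any domain
and has zero $(n-1)$-dimensional measure, so gradient bounds on $\Omega$
can be integrated as if $\Lambda$ were absent. If $v$ is admissible on
$\Omega$, then $e^{a\bar v}$ extends to a positive superharmonic function
on $\R^n$, and $v$ is bounded below. Comparison with the fundamental
solution and the mean value inequality give
\begin{gather}
m_v(x,t)\ge m_v(x,t')\ge m_v(x,t)-2\log(t'/t)\qquad(t\le t'),\label{s1}\\
\avg_{B(x,t)}e^{a\bar v}\le2^ne^{am_v(x,t)},\qquad
\avg_{B(x,t)}\bar v\le m_v(x,t)+C.\label{s2}
\end{gather}
Also $m_v(x',t)\ge m_v(x,t+|x-x'|)$, so $m_v$ is continuous.

If admissible functions $v_i$ converge to an admissible $v$ locally
uniformly on $\Omega$, and $z_i\to z$, then
\begin{equation}\label{s3}
m_{v_i}(z_i,t)\to m_v(z,t).
\end{equation}
Indeed, the upper limit is clearly at most $m_v(z,t)$. The mean value
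inequality on balls of radius $\epsilon$ and Fatou's lemma show that the
lower limit is at least $m_v(z,t+\epsilon)$ for every $\epsilon>0$.

\step2 {\it A solution with small lengths is bounded.}

\begin{lem}\label{remov}
There is $\delta_0\in(0,\frac14)$, depending only on $(f,\Gamma)$, with
the following property. Let $v$ be a solution on $\Omega$, $x_0\in\R^n$
and $\tau>0$. If
\[
\int_0^\tau e^{m_v(y,t)}dt\le\delta_0\qquad\mbox{for all }
y\in\overline{B(x_0,\tau)}\setminus\Lambda,
\]
then $v$ is bounded above on $B(x_0,\tau/8)\setminus\Lambda$.
\end{lem}

\pf We work in the flat background, omit the bars, and dilate so that
$\tau=1$. The constants $c,C$ depend only on $(f,\Gamma)$. We shall choose
$c_1$ small, then $N$ large, then $\delta_0$ small.

Let $(F^{ij})$ be the derivative of $F$ at $A[v]$. By concavity and
homogeneity, $F^{ij}M_{ij}\ge F(M)\ge0$ on $\overline U$, and
$F^{ij}A[v]_{ij}=e^{2v}$. In particular $\sum F^{ii}\ge F(I)$. Define
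\[
L\varphi=\Big(\sum F^{ii}\Big)^{-1}F^{ij}
\big(-\varphi_{ij}+2v_i\varphi_j-(\nabla v\cdot\nabla\varphi)\delta_{ij}\big),
\]
so that $L\varphi\ge0$ at an interior maximum of $\varphi$. For
$\varphi=w-v$, the symmetric part of the matrix in the last parentheses
is $A[w]-A[v]+Q(\nabla\varphi)$. So if $A[w]-\omega I\in\overline U$ with
$\omega\ge0$, then (\ref{gam}) gives
\begin{equation}\label{L1}
L\varphi\ge\omega+2\gamma|\nabla\varphi|^2-Ce^{2v},\qquad
Le^{\gamma\varphi}\ge\gamma e^{\gamma\varphi}
\big(\gamma|\nabla\varphi|^2-Ce^{2v}\big).
\end{equation}
The same identity with $w=0$ shows that $|Lv|\le C(|\nabla v|^2+e^{2v})$.

On $\R^n\setminus\Lambda$ consider the continuous functions
\begin{gather*}
H=1-e^{\gamma(N-v)}-\eta e^{\gamma(V-v)},\qquad
P(x)=\int_0^1e^{m_V(x,t)}dt,\\
S(x)=\int_0^1\Theta\big(m_v(x,t),v(x)\big)dt,\qquad
\Theta(m,k):=\int_{-\infty}^me^j\big(1-e^{\gamma(j+N-k)}\big)^+dj,
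\end{gather*}
and
\[
{\cal E}(x)=H(x)+S(x)-\epsilon P(x)-2|x-x_0| .
\]
The function $\Theta$ is nondecreasing in $m$, and
$0\le\Theta\le\min(e^m,e^{k-N})$. Thus $0\le S\le\delta_0$ on
$\overline{B(x_0,1)}\setminus\Lambda$. By Lemma \ref{polar},
$P\to\infty$ at $\Lambda$. By (\ref{L1}),
\begin{equation}\label{LH}
LH\le Ce^{2v}(1-H).
\end{equation}

Suppose that $e^{\gamma(N-v)}<\frac18$ at some point of
$B(x_0,\frac18)\setminus\Lambda$. Choose $\eta>0$ and then
$0<\epsilon\le\eta^{1/\gamma}e^{-N}$ so small that ${\cal E}>\frac12$ at
this point. Then ${\cal E}$ attains its maximum over
$\overline{B(x_0,1)}\setminus\Lambda$ at some $y$, and
\[
|y-x_0|<\tfrac12,\qquad H(y)>\tfrac14,\qquad k:=v(y)>N .
\]
We shall find a nearby point at which ${\cal E}$ is larger.

Since $m_v(y,1)\le\log\delta_0<k-N$, there is $t_0\in(0,1)$ with
$m_v(y,t_0)=k-N$. Put $\rho=e^{-N/4}t_0$ and
\[
b=\int_0^1\int_{-\infty}^{\min(m_v(y,t),\,k-N)}e^{j+\gamma(j+N-k)}\,dj\,dt .
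\]
The inner integral is at most $e^{m_v(y,t)}$, and it equals
$e^{k-N}/(1+\gamma)$ for $t\le t_0$. Hence
\begin{equation}\label{b}
b\le\delta_0,\qquad\rho e^{k-N}\le2e^{-N/4}b,\qquad
(\rho e^k)^2\le4e^{2N}\delta_0\,b .
\end{equation}

We construct a barrier on
$G=\{x\in B(y,\rho)\setminus\Lambda:|v(x)-k|<1\}$. For $N$ large,
$3\rho\le t_0$, so $v\ge k-N$ on $B(y,3\rho)\setminus\Lambda$. For
$x\in B(y,\rho)$, (\ref{s1}) and (\ref{s2}) give
\[
\avg_{B(x,2\rho)}v\le m_v(y,\rho)+C\le k-N/2+C .
\]
The function $w=\chi_k((1-\epsilon')v+\epsilon'V)$ is admissible on
$\R^n$. Both $v$ and $V$ are locally integrable and locally bounded
below. So for small $\epsilon'>0$ we have
$\min(v,k)-1\le w\le k+1$ on $B(y,3\rho)\setminus\Lambda$, and the mean
values of $w$ obey the bound just displayed, with a larger $C$. By Lemma
\ref{aver} and (\ref{L1}), the function $\zeta=w^{[2\rho]}-v$ satisfies
\[
L\zeta\ge cN^2\rho^{-2}-Ce^{2k},\qquad|\zeta-\zeta(y)|\le N
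\qquad\mbox{on }G .
\]
Put $\xi=e^{\gamma(k-v)}$ and
\[
\Xi=\xi+c_1\big((v-k)^2+\rho^{-2}|x-y|^2\big)+N^{-3/2}(\zeta-\zeta(y)).
\]
On $G$,
\[
L\Xi\ge c|\nabla v|^2-Cc_1\big(|\nabla v|^2+\rho^{-2}\big)
+cN^{1/2}\rho^{-2}-Ce^{2k}.
\]
Choosing the constants in the stated order and using (\ref{b}), we obtain
\[
\Xi(y)=1,\qquad\Xi\ge0\ \mbox{ and }\ L\Xi\ge\rho^{-2}\ \mbox{ on }G,\qquad
\Xi\ge\xi+\frac{c_1}2\ \mbox{ on }\partial G\setminus\Lambda .
\]

Since $v$ is bounded on $G$, the function $H-b\Xi$ tends to $-\infty$ at
$\Lambda\cap\overline G$. It attains its maximum over
$\overline G\setminus\Lambda$ at some $y'$, and $H(y')\ge H(y)-b\ge0$. If
$y'\in G$, then (\ref{LH}) gives $0\le Ce^{2k}-b\rho^{-2}$, which
contradicts (\ref{b}) for small $\delta_0$. Thus $y'\in\partial G$, and
\begin{equation}\label{i1}
H(y')-H(y)\ge b(\xi(y')-1)+c_1b/2 .
\end{equation}

Let $k'=v(y')\le k+1$. As $m_v(y',t)\ge m_v(y,t+\rho)$, we have
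\[
S(y')\ge\int_0^1\Theta(m_v(y,t),k')\,dt-\rho e^{k'-N}.
\]
For $j<k-N$ we apply the inequality
$(1-X\xi(y'))^+\ge(1-X)+X(1-\xi(y'))$ with $X=e^{\gamma(j+N-k)}$, and we
discard the other values of $j$. This gives
\begin{equation}\label{i2}
S(y')-S(y)\ge b(1-\xi(y'))-\rho e^{k+1-N}.
\end{equation}
Next, $H(y')\ge0$ implies $e^{V(y')}\le\eta^{-1/\gamma}e^{k+1}$. We have
$m_V(y',t)\le V(y')$ for all $t$, and $m_V(y',t)\le m_V(y,t-\rho)$ for
$t>\rho$. Therefore
\begin{equation}\label{i3}
\epsilon\big(P(y')-P(y)\big)\le\epsilon\rho e^{V(y')}\le\rho e^{k+1-N}.
\end{equation}
Finally $|y'-y|\le\rho\le\rho e^{k-N}$. Combining (\ref{b})--(\ref{i3}),
\[
{\cal E}(y')-{\cal E}(y)\ge\big(c_1/2-Ce^{-N/4}\big)b>0
\]
for $N$ large. Since $y'\in B(x_0,1)$, this contradicts the choice of $y$.
\fin

\step3 {\it Gradient estimates by moving spheres.}

Let ${\cal B}_\lambda={\cal B}_\lambda(z)$ be the geodesic ball of $\Sn$
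with center $z$ and radius $\lambda<\pi$, let $\iota$ be the conformal
reflection in its boundary, and put
\[
v_\lambda=v\circ\iota+\log|\iota'|,\qquad\Lambda_\lambda=\iota(\Lambda).
\]
Thus $e^{2v_\lambda}g_0=\iota^*(e^{2v}g_0)$. If $\lambda<\pi/2$, then
$|\iota'|<1$ outside $\overline{{\cal B}_\lambda}$. Consider the
inequality
\begin{equation}\label{ms}
v_\lambda\le v\qquad\mbox{outside }{\cal B}_\lambda,
\end{equation}
at the points where both sides are defined. It holds for small $\lambda$
whenever $v$ is smooth near $z$ and bounded below; this is the usual
first step of the method (see \cite{LL1}).

Suppose that (\ref{ms}) holds and that $v$ is smooth near
$x\in\partial{\cal B}_\lambda$. Differentiating along the outer normal
$\nu$, we get $\partial_\nu v(x)\ge-\cot\lambda$. Now suppose that
(\ref{ms}) holds for a dense set of centers $z$ and all
$\lambda<\min(\pi/2,d(z,Y))$, where $Y$ is closed. Using spheres through
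$x$ of radius close to $d(x,Y)/2$, we find
\begin{equation}\label{grad}
|\nabla v(x)|\le2/d(x,Y).
\end{equation}
This is the spherical form of \cite[Lemma 1]{LL}.

\begin{lem}\label{ms1}
Let $K>0$ be smooth and strictly decreasing on $\R$, and let
$Y\subset\Sn$ be closed. Let $v\in C^\infty(\Sn)$ satisfy $A[v]\in U$ and
$F(A[v])\ge e^{2v}K(v)$, with equality outside $Y$. Then (\ref{grad})
holds outside $Y$.
\end{lem}

\pf Let $\lambda<\min(\pi/2,d(z,Y))$. Outside
$\overline{{\cal B}_\lambda}$ we have
\[
F(A[v_\lambda])=e^{2v_\lambda}K(v\circ\iota)<e^{2v_\lambda}K(v_\lambda).
\]
So $v-v_\lambda$ is a strict supersolution of a linear elliptic equation
with bounded coefficients. If (\ref{ms}) holds, the strong maximum
principle and the Hopf lemma show that $v-v_\lambda$ is positive outside
$\overline{{\cal B}_\lambda}$ and has positive normal derivative on the
boundary. Then (\ref{ms}) persists for nearby radii. It is also a closed
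condition, so it holds in the whole range. \fin

\begin{lem}\label{ms2}
Let $Z\subset\Lambda$ be closed, and let $v$ be a solution on $\Omega$
which is bounded above near each point of $\Lambda\setminus Z$. Then
either $|\nabla v|\le2/d(\cdot,Z)$ on $\Omega$, or
\begin{equation}\label{round}
e^{-\bar v}=\alpha+\beta|x-x_0|^2\qquad
\mbox{for some }\alpha,\beta>0,\ x_0\in\R^n .
\end{equation}
\end{lem}

\pf For $z\in\Omega$ let $\bar\lambda\le d(z,Z)$ be the largest number
such that (\ref{ms}) holds for all smaller radii. We claim that
\begin{equation}\label{alt}
\bar\lambda<d(z,Z)\quad\mbox{implies}\quad v_{\bar\lambda}\equiv v .
\end{equation}
Suppose not, and let $\Lambda'=\Lambda\cup\Lambda_{\bar\lambda}$. The
complement of $\overline{{\cal B}_{\bar\lambda}}\cup\Lambda'$ is
connected. So $v>v_{\bar\lambda}$ there, and
$\partial_\nu(v-v_{\bar\lambda})>0$ on
$\partial{\cal B}_{\bar\lambda}\setminus\Lambda$. Consequently, given any
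open neighborhood ${\cal N}$ of $\Lambda'$, inequality (\ref{ms}) holds
outside ${\cal N}$ for all $\lambda$ close to $\bar\lambda$. Inside
${\cal N}$ we prove a maximum principle for small sets, in the spirit of
Berestycki and Nirenberg \cite{BN}.

Pass to the flat background of a stereographic chart whose pole is not in
$\Lambda'$, keeping the same letters for the conformal factors. Fix a ball
$B'$ containing $\Lambda'$. For $\lambda$ near $\bar\lambda$ we have
$|v_\lambda|\le C_0$ and $v\ge-C_0$ on $B'\setminus{\cal B}_\lambda$. The
function $W_\lambda=\frac12(V+V_\lambda)$ is admissible and locally
integrable, and tends to $+\infty$ at $\Lambda\cup\Lambda_\lambda$. For
large $k\ge C_0$ put $\psi=(\chi_k(W_{\bar\lambda}))^{[1]}$. Then
$|\psi|\le k$ on $B'$. By Lemma \ref{aver}, $F(A[\psi])\ge ck^2$ on some
neighborhood ${\cal N}\subset B'$ of $\Lambda'$, with $c>0$ independent of
$k$.

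Let $\lambda$ be close to $\bar\lambda$, and let $q\le2C_0$ be the
supremum of $v_\lambda-v$ on
${\cal N}\setminus\overline{{\cal B}_\lambda}$. Suppose that $q>0$. Put
$\epsilon=q/(8k)\le\frac14$ and
\[
w=(1-\epsilon-\epsilon')v+\epsilon\psi+\epsilon'W_\lambda .
\]
Note that $\epsilon|v_\lambda-\psi|\le q/4$. As $\epsilon'\downarrow0$, the
supremum of $v_\lambda-w$ on
${\cal N}\setminus\overline{{\cal B}_\lambda}$ is therefore at least
$q/2-o(1)$, while its boundary values are at most $q/4+o(1)$. Moreover
$v_\lambda-w\to-\infty$ at $\Lambda\cup\Lambda_\lambda$. So for small
$\epsilon'<\epsilon$ there is an interior maximum. There
$A[v_\lambda]\ge A[w]$, and (\ref{conv}) gives
\[
e^{2v_\lambda}\ge(1-2\epsilon)e^{2v}+c\epsilon k^2
\ge(1-2\epsilon)e^{2v_\lambda-2q}+ckq/8 .
\]
Hence $ckq/8\le3e^{2C_0}q$, which is false for large $k$. Thus (\ref{ms})
holds beyond $\bar\lambda$. This contradiction proves (\ref{alt}).

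\smallskip\noindent{\bf Case 1.}\ $\bar\lambda=d(z,Z)$ for all
$z\in\Omega$. Then (\ref{grad}) holds with $Y=Z$.

\smallskip\noindent{\bf Case 2.}\ $v\equiv v_{\bar\lambda}$ for some $z$
with $\bar\lambda<d(z,Z)$. Then $v$ is bounded, and we may apply
(\ref{alt}) with $Z=\emptyset$. Comparison of volumes shows that
(\ref{ms}) fails for $\lambda$ near $\pi$. So every $z\in\Omega$ is the
center of a sphere whose reflection preserves the measure
$e^{nv}dvol_{g_0}$. This measure has a unique conformal barycenter $p$ in
the hyperbolic ball bounded by $\Sn$ (see \cite{DE}), and all these
reflections fix $p$. The hyperplane of the reflection belonging to $z$ is
thus the one through $p$ orthogonal to the diameter ending at $z$. As
$\Omega$ is dense, these hyperplanes are dense among all hyperplanes
through $p$. The measure is then invariant under the whole stabilizer of
$p$, which gives (\ref{round}). \fin

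\step4 {\it Two sources.}

Given $R$ and $\theta$, put
\[
M_0(v)=m_v(0,1)-\theta,\qquad M_j(v)=m_v(x_j,R)-\theta\quad(j=1,2).
\]

\begin{lem}\label{two}
There is $R\in(0,\frac14)$ such that the following holds for all
sufficiently negative $\theta$. Let $Z\subset\{x_1,x_2\}$ and
$D=\Sn\setminus\bigcup_{x_j\in Z}B(x_j,R)$. Let $v$ be admissible on
$\Omega$, with
\[
|\nabla v|\le4/d(\cdot,Z),\qquad F(A[v])\le e^{2v}+e^{(a+2)\theta-av}
\qquad\mbox{on }D\setminus\Lambda .
\]
Suppose that $0\le\min(M_1(v),M_2(v))\le1$, and that $M_j(v)=0$ whenever
$x_j\in Z$. Then $Z=\{x_1,x_2\}$ and $M_0(v)<-1$.
\end{lem}

\pf Here $C$ is independent of $R$ and $\theta$, and $C_R$ is independent
of $\theta$. The gradient bound, (\ref{s1}) and (\ref{s2}) give
$|\bar v-m_v(x_j,R)|\le C$ on $\{R\le|x-x_j|\le2R\}$ for $j=1,2$. Hence
$|v-\theta|\le C_R$ and $F(A[v])\le C_Re^{2\theta}$ on $D\setminus\Lambda$.

Define $w$ by $\bar w=-\log(|x-x_1||x-x_2|)$. The metric $e^{2w}g_0$ is a
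round cylinder and $w$ is bounded below, so $F(A[w])\ge c>0$ by
(\ref{cyl}). For $0<\epsilon<\frac12$, the function
$v-(1-\epsilon)w-\epsilon V$ attains its maximum on $D\setminus\Lambda$.
At an interior maximum we would have $C_Re^{2\theta}\ge c/2$, which is
false for sufficiently negative $\theta$. Hence $Z\ne\emptyset$, and
letting $\epsilon\to0$ we get
\[
v-w\le\sup_{\partial D\setminus\Lambda}(v-w)\le\theta+C+\log R
\qquad\mbox{on }D\setminus\Lambda .
\]
In particular $\bar v\le\theta+C+\log R$ on $B(0,\frac12)\setminus\Lambda$,
so $M_0(v)\le C+\log R$. If $x_j\notin Z$, then $|\nabla v|\le C$ on
$B(x_j,\frac32)\setminus\Lambda$, and $M_j(v)\le C+\log R$ as well. It
suffices to choose $R$ with $C+\log R<-1$. \fin

Fix such $R$ and $\theta$. We shall work with functions satisfying
\begin{equation}\label{B}
0\le M_1(v)\le1,\qquad0\le M_2(v)\le1,\qquad M_0(v)\le-1,
\end{equation}
and we shall need the strict inequalities
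\begin{equation}\label{Bs}
M_1(v)<1,\qquad M_2(v)<1,\qquad M_0(v)<-1 .
\end{equation}
A function of the form (\ref{round}) cannot satisfy (\ref{B}). Indeed, on
$B(0,1)$ it would obey
$e^{-\bar v}\le e^{-\bar v(x_1)}+e^{-\bar v(x_2)}\le2e^{-\theta}$, so that
$M_0(v)\ge-\log2$.

Condition (\ref{B}) also provides compactness. For admissible $v$, by
(\ref{s1}) and (\ref{s2}), it bounds $\bar v$ from below and the mean of
$e^{a\bar v}$ from above on any fixed ball. Hence, if $Y\subset\Lambda$ is
closed, local gradient bounds on the connected set $\Sn\setminus Y$ give
local bounds for $|v|$ there, and the local estimates apply. By
(\ref{s3}), the $M_j$ pass to the limit.

\step5 {\it Choice of the remaining sources.}

Let $\delta>0$ be a constant to be fixed in the next proof. We shall
choose radii $r_0=1$ and $r_i<r_{i-1}/2$, and finite sets $E_i\subset E$
such that the balls $B(z,r_i)$, $z\in E_i$, cover $E$. Let $J_l$ consist
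of the indices $1,2$ and of the pairs $\alpha=(i,z)$ with $1\le i\le l$
and $z\in E_i$. For such a pair put $x_\alpha=z$ and
\[
M_\alpha(v)=\int_{r_i}^{r_{i-1}}e^{m_v(z,t)}dt-\delta .
\]
These functionals also pass to the limit, by (\ref{s3}) and dominated
convergence. Let
\[
Z_l(v)=\{x_\alpha:\alpha\in J_l,\ M_\alpha(v)\le0\},
\]
and let ${\cal M}_l$ be the set of solutions $v$ on $\Omega$ which satisfy
(\ref{B}) and are bounded above near each point of
$\Lambda\setminus Z_l(v)$. By Lemma \ref{ms2},
\begin{equation}\label{gM}
|\nabla v|\le2/d(\cdot,Z_l(v))\quad\mbox{on }\Omega,\qquad v\in{\cal M}_l .
\end{equation}

\begin{lem}\label{scales}
One can choose $\delta$, and then successively $r_l$ and $E_l$, so that
for each $l\ge0$ every $v\in{\cal M}_l$ satisfies (\ref{Bs}).
\end{lem}

\pf For $l=0$ this follows from (\ref{gM}) and Lemma \ref{two}. Assume it
for $l-1$. Suppose that it fails for $l$ along a sequence of choices
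$r_l=r\to0$, with corresponding sets $E_l$, and let $v_r\in{\cal M}_l$
violate (\ref{Bs}). By (\ref{gM}), a subsequence converges in
$C^\infty_{loc}(\Omega)$ to a solution $v$ which satisfies (\ref{B}) and
violates (\ref{Bs}).

We may assume that $Z=Z_{l-1}(v_r)$ is independent of $r$. Then
$Z\subset Z_{l-1}(v)$. We may also assume that the sets
$\{z\in E_l:M_{(l,z)}(v_r)\le0\}$ converge in the Hausdorff sense to a
compact, possibly empty, set $Z'\subset E$. By (\ref{gM}), (\ref{s3}) and
Fatou's lemma,
\begin{equation}\label{lim}
|\nabla v|\le2/d(\cdot,Z\cup Z')\ \mbox{ on }\Omega,\qquad
\int_0^{r_{l-1}}e^{m_v(z,t)}dt\le\delta\ \mbox{ for }z\in Z' .
\end{equation}
We show that $v$ is bounded above near every $x_0\in\Lambda\setminus Z$.
Then $v\in{\cal M}_{l-1}$, contrary to the induction hypothesis.

If $x_0\notin Z'$, this follows from the gradient bound. Let $x_0\in Z'$,
and take $\tau<r_{l-1}$ with $B(x_0,4\tau)\cap Z=\emptyset$. Given
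$y\in\overline{B(x_0,\tau)}\setminus\Lambda$, let $z\in Z'$ be nearest to
$y$ in the Euclidean distance, and put $\rho=|y-z|/2$. Then $z$ is also a
nearest point of $Z\cup Z'$. For $t\ge\rho$ we have $B(z,t)\subset B(y,3t)$,
so by (\ref{s1})
\[
m_v(y,t)\le m_v(y,3t)+2\log3\le m_v(z,t)+2\log3 .
\]
By (\ref{lim}), the oscillation of $\bar v$ on $B(y,\rho)\setminus\Lambda$
is bounded by a constant $C$ depending only on $\max_{x\in\Lambda}|x|$. So
for $t<\rho$,
\[
m_v(y,t)\le m_v(y,\rho)+C\le m_v(z,t)+C+2\log3 .
\]
Therefore $\int_0^\tau e^{m_v(y,t)}dt\le9e^C\delta$. We fix
$\delta=e^{-C}\delta_0/9$, which does not depend on $l$, and apply Lemma
\ref{remov}. \fin

\step6 {\it For each $l$ there is a solution $v_l$ on $\Sn\setminus E$
which satisfies (\ref{B}), $|\nabla v_l|\le2/d(\cdot,E)$, and
$M_\alpha(v_l)\ge0$ for all $\alpha\in J_l$.}

For positive $\psi\in C^{2,1/2}(\Sn)$, the problem
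\[
e^{av}F(A[v])=\psi,\qquad A[v]\in U\qquad\mbox{on }\Sn
\]
has a unique solution $v=T\psi\in C^{4,1/2}(\Sn)$. Indeed, the maximum
principle gives uniqueness and the bounds
$\min\psi\le F(I/2)e^{av}\le\max\psi$. The linearized operator has a
positive zeroth order coefficient and is invertible. With the local
estimates, the continuity method applies, starting from constant $\psi$.
The map $T$ is continuous, and it is bounded on bounded sets of functions
$\psi$ with a common positive lower bound. Concavity gives
$F(M)\le\frac1nF(I)\,{\rm tr}\,M$, and so
$(-\Delta+a(a+1))e^{av}\ge c\psi$. The Green's function of this operator
has a positive lower bound. Thus
\begin{equation}\label{mass}
\int_{\Sn}\psi\le C\min_{\Sn}e^{aT\psi}.
\end{equation}

For small $\eta>0$ and $\alpha\in J_l$, choose a smooth function
$\varphi_\alpha\ge0$, not identically zero, supported in
$B(x_\alpha,\eta)$. For $s,\kappa\in[0,1]$ put
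\[
h_\kapp(v)=\frac{\kappa e^{(a+2)v}}{1+\eta e^{(a+2)v}}
+(1-\kappa)e^{(a+2)\theta}.
\]
Let $M_j^s=M_j$ for $j=1,2$, and $M^s_\alpha=M_\alpha+(1-s)\delta$ for the
other indices. On $C^{2,1/2}(\Sn)\times\R^{J_l}$ consider the compact maps
\[
\Phi_{s,\kappa}(v,t)=\Big(T\Big(h_\kappa(v)
+\sum_\alpha t_\alpha^+\varphi_\alpha\Big),\
\big((t_\alpha-M^s_\alpha(v))^+\big)_{\alpha\in J_l}\Big).
\]
At a fixed point $v$ is smooth, and
\begin{equation}\label{comp}
t_\alpha\ge0,\qquad M_\alpha^s(v)\ge0,\qquad t_\alpha M^s_\alpha(v)=0 .
\end{equation}
The function $K(v)=e^{-(a+2)v}h_\kappa(v)$ is strictly decreasing. So by
Lemma \ref{ms1},
\begin{equation}\label{gF}
|\nabla v|\le2/d(\cdot,Y),\qquad
Y=\bigcup_{t_\alpha>0}\overline{B(x_\alpha,\eta)} .
\end{equation}

For fixed $\eta$, the fixed points satisfying (\ref{B}) form a bounded set,
uniformly in $s$ and $\kappa$. In fact (\ref{B}) and (\ref{s1}) bound
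$\min v$ from both sides. Then (\ref{mass}) bounds $t$, the boundedness of
$h_\kappa$ bounds $\max v$, and the local estimates bound the derivatives.
Let ${\cal O}$ be the set of all $(v,t)$ which satisfy (\ref{Bs}) and lie
in a large open ball containing these fixed points. A fixed point on
$\partial{\cal O}$ satisfies (\ref{B}) and violates (\ref{Bs}). We exclude
such points along a path from $(s,\kappa)=(1,1)$ to $(0,0)$.

\smallskip\noindent{\bf Case 1.}\ $\kappa=1$, $0\le s\le1$. Suppose that
such points exist for a sequence $\eta\to0$. We may assume that
$Z=\{x_\alpha:t_\alpha>0\}$ is the same along the sequence. By (\ref{gF}),
a subsequence converges in $C^\infty_{loc}(\Sn\setminus Z)$ to a solution
$v$, which satisfies (\ref{B}) and violates (\ref{Bs}). By (\ref{comp}),
$t_\alpha>0$ implies $M_\alpha\le M^s_\alpha=0$. Hence $Z\subset Z_l(v)$
and $v\in{\cal M}_l$, contradicting Lemma \ref{scales}.

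\smallskip\noindent{\bf Case 2.}\ $s=0$, $0\le\kappa\le1$. For
$\alpha\ne1,2$ we have $M^0_\alpha>0$, so $t_\alpha=0$. For small $\eta$,
Lemma \ref{two} with $Z=\{x_j:t_j>0\}$ applies to every fixed point with
$\min(M_1,M_2)\le1$. It gives $M_1=M_2=0$ and $M_0<-1$, so (\ref{Bs})
holds.

\smallskip
It remains to compute the degree at $(0,0)$. A fixed point of $\Phi_{0,0}$
has $t\ne0$. Otherwise $v$ would be the constant given by
$F(I/2)e^{av}=e^{(a+2)\theta}$, for which $M_1<0$ when $\theta$ is
sufficiently negative, as we may assume. Thus $\min(M_1,M_2)=0$, and by
Case 2 all fixed points of $\Phi_{0,0}$ lie in ${\cal O}$.

Now multiply the second component of $\Phi_{0,0}$ by a parameter in
$[0,1]$. At a fixed point of the resulting map, $t_\alpha>0$ implies
$\alpha\in\{1,2\}$ and $M_\alpha(v)\le0$. By (\ref{mass}), all these fixed
points lie in a bounded set. When the parameter is $0$, the map is
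$(v,t)\mapsto(T(e^{(a+2)\theta}+\sum t_\alpha^+\varphi_\alpha),0)$. Scaling
the $\varphi_\alpha$ to zero deforms it to a constant map without moving
its only fixed point. By excision and homotopy invariance of the
Leray--Schauder degree,
\[
\deg({\rm Id}-\Phi_{1,1},{\cal O},0)=\deg({\rm Id}-\Phi_{0,0},{\cal O},0)=1
\]
for all small $\eta$. So $\Phi_{1,1}$ has a fixed point in ${\cal O}$.
Letting $\eta\to0$ and using (\ref{comp}) and (\ref{gF}), we obtain $v_l$.

\step7 {\it Completeness.}

A subsequence of $v_l$ converges in $C^\infty_{loc}(\Sn\setminus E)$ to a
solution $v$ which satisfies (\ref{B}) and $M_\alpha(v)\ge0$ for all
$\alpha\in\bigcup_lJ_l$. Let $x\in E$ and $i\ge1$, and take $z\in E_i$ with
$|x-z|<r_i$. For $t\ge r_i$, (\ref{s1}) gives
$m_v(x,t)\ge m_v(z,2t)\ge m_v(z,t)-2\log2$. Hence
\begin{equation}\label{gain}
\int_{r_i}^{r_{i-1}}e^{m_v(x,t)}dt\ge\frac\delta4
\qquad\mbox{for all }x\in E,\ i\ge1 .
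\end{equation}
Suppose that a curve leaves every compact subset of $\Sn\setminus E$ and
has finite length for $g=e^{2v}g_0$. Since $v$ is bounded below, the curve
converges to a point $x\in E$. It crosses all the spheres $\partial B(x,t)$
with $0<t<t_1$, for some $t_1>0$. Its length is therefore at least
$\int_0^{t_1}e^{m_v(x,t)}dt$, which is infinite by (\ref{gain}). So $g$ is
complete.

Finally $\theta\le m_v(x_1,R)\le\theta+1$, and $\theta$ can be any
sufficiently negative number. This gives infinitely many solutions and
ends the proof of Theorem \ref{t2}.

\medskip
We turn to Theorem \ref{t1}. By the Liouville theorem of A.~Li and Y.Y.~Li
\cite{LL2}, every solution on $\R^n$ has the form (\ref{round}), and so is
incomplete. This proves that the conditions are necessary.

For sufficiency, a multiple of $g_0$ is a solution if $\Omega=\Sn$. If the
complement has at least two points, then in view of Theorem \ref{t2} we
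only have to verify (\ref{cyl}). Suppose that it fails. Let
$\lambda\in\Gamma$, and let $s$ be the mean of $\lambda_2,\dots,\lambda_n$.
By (\ref{h1}), $(\lambda_1,s,\dots,s)\in\Gamma$. If $\lambda_1+s\le0$, then
$s>0$ and (\ref{cyl}) follows. Hence
\[
(n-2)\lambda_1+\sum_i\lambda_i=(n-1)(\lambda_1+s)>0,
\]
which means that $\hat g$ has positive Ricci curvature. Carron and Herzlich
\cite{CH} proved that a complete noncompact locally conformally flat
manifold with $Ric\ge0$ is flat, locally isometric to a round cylinder, or
conformally diffeomorphic to $\R^n$. Only the last case is possible here.
By Liouville's theorem on conformal maps, $\Sn\setminus\Omega$ is then a
single point. This contradiction proves Theorem \ref{t1}.

\medskip
It remains to prove Corollary \ref{c1}. Let $\beta=(\mu-1)/2$, and place the
pole outside $E$. There are balls $B(z_j,\rho_j)$ with $z_j\in E$ and
$\sum\rho_j^\beta<\infty$ which cover each point of $E$ infinitely often.
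Put
\[
w_j=\log\frac{\rho_j}{|x-z_j|^2},\qquad
\bar V=\frac1\beta\log\sum_je^{\beta w_j},\qquad
p_j=\nabla w_j-\nabla\bar V ;
\]
compare the barriers of Y.Y.~Li and Nguyen \cite{LN}. The metric
$\hat g=e^{2\bar V}|dx|^2$ is smooth on $\Sn\setminus E$ and is bounded
below by a positive multiple of $g_0$. Since $A[w_j]=0$, direct
differentiation gives
\[
A[\bar V]=\sum_je^{\beta(w_j-\bar V)}\big(Q(p_j)-\beta p_j\otimes p_j\big).
\]
The matrix in parentheses has eigenvalues
$\frac12|p_j|^2(-\mu,1,\dots,1)$, so
$\lambda(A_{\hat g})\in\overline\Gamma$. On $B(z_j,2\rho_j)\setminus E$ we
have $e^{\bar V}\ge1/(4\rho_j)$. Every final segment of a curve tending to a
point of $E$ crosses one of the annuli $\rho_j\le|x-z_j|\le2\rho_j$, and so
has length at least $\frac14$. Thus $\hat g$ is complete, and Theorem
\ref{t2} applies.

For $\Gamma_k$, condition (\ref{cyl}) means $k<n/2$. The necessity of this
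condition, and of having two points, was shown in the proof of Theorem
\ref{t1}.

\end{document}
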